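# Spectral Sparsifiers on Dynamic Streams in Almost-Linear Space and Polylogarithmic Update Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Streaming algorithms store little of a changing graph but are slow to answer. Dynamic algorithms answer quickly but store every edge. Bhattacharya, Henzinger, Nanongkai and Tsourakakis [STOC'15] obtained small space and fast updates together for densest subgraph, and asked which other fundamental problems allow this. We answer their question for spectral sparsification, which preserves all cuts, effective resistances and Laplacian quadratic forms at once.

For every constant $\delta>0$, we maintain an explicit $(1\pm\epsilon)$-spectral sparsifier of an $n$-vertex graph under edge insertions and deletions, using $O(n^{1+\delta}/\epsilon^2)$ bits and polylogarithmic amortized update time. The space is optimal up to the factor $n^\delta$. Earlier algorithms either keep the whole graph [Abraham et al., FOCS'16] or spend at least linear time whenever the sparsifier is needed [Kapralov et al., SODA'20]. Our main tool is an expander hierarchy for electrical energy, in which overlapping partitions of unity take the place of clusters.

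## 1 Introduction

Two lines of research deal with graphs that change by edge updates. Work on *graph streams* minimizes memory. Since Ahn, Guha and McGregor [AGM12], its main device has been a linear sketch that is cheap to update and is decoded once, when the stream ends. Work on *dynamic algorithms* minimizes the time needed to keep a solution current, and assumes that the graph is at hand.

Bhattacharya, Henzinger, Nanongkai and Tsourakakis [BHNT15] met both objectives for densest subgraph. They closed by asking for similar algorithms for other fundamental problems, naming shortest paths and matching as examples. We study spectral sparsification because it serves many problems at once. A small-space dynamic sparsifier can be placed in front of any algorithm that only needs approximate cuts or energies. It also gives approximate distances.

### 1.1 Problem definition

The *energy* of a function $f$ on the vertices of a weighted graph $J$ is $\mathcal E_J(f)=\sum_{uv\in J}w_{uv}(f(u)-f(v))^2$. An *$\epsilon$-sparsifier* of $G$ is a reweighted subgraph $\tilde G$ with $|\mathcal E_{\tilde G}(f)-\mathcal E_G(f)|\le\epsilon\,\mathcal E_G(f)$ for all $f$.

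**Our model.** The input is a simple unweighted graph on $n$ vertices, initially empty. Each update inserts an absent edge or deletes a present one, and is seen only once. After every update the algorithm must hold the edge list of an $\epsilon$-sparsifier. Its space includes this list and all stored random bits. Time is measured on a word RAM.

### 1.2 Our results

**Theorem 1.1.** *Fix constants $\delta\in(0,1)$ and $c\ge1$, and let $\epsilon\in(0,1/2)$. There is a randomized algorithm that processes $n^c$ updates and has the following properties with probability at least $1-n^{-c}$.*

- *It holds an $\epsilon$-sparsifier after every update.*
- *It uses $O(n^{1+\delta}/\epsilon^2)$ bits of space.*
- *After $O(n^{1+\delta}/\epsilon^2)$ preprocessing time, its amortized update time is $\mathrm{polylog}(n)$. The exponent of the logarithm depends only on $\delta$.*

For $\epsilon\ge n^{-1/2}$, merely storing a sparsifier can take $\Omega(n/\epsilon^2)$ bits [CKST19]. So the space is within a factor $n^\delta$ of optimal. We do not reach $\tilde O(n)$ space or worst-case update time.

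**Oblivious adversary.** The update sequence must be independent of the algorithm's coins. This is unavoidable. An adversary who repeatedly deletes the reported edges learns the entire graph, which forces $\Omega(n^2)$ bits.

Section 6 gives three extensions:

- polynomially bounded integer weights;
- a sparsifier with only $\tilde O(n/\epsilon^2)$ edges;
- distance queries with stretch $n^{2/3+o(1)}$, in $O(n^{1+\delta})$ space and $n^{o(1)}$ amortized time.

The last addresses the shortest-paths question of [BHNT15]. Filtser, Kapralov and Nouri [FKN21] conjecture that the exponent $2/3$ is optimal for spanners recovered from near-linear-size sketches, even with unlimited time.

### 1.3 Previous work

For densest subgraph, ratio $1+\epsilon$ is now known both in streams [MTVV15] and dynamically [SaW20]. Connectivity can be maintained in $\tilde O(n)$ space and polylogarithmic time [GKKT15].

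For spectral sparsifiers the two objectives have been met separately. Kapralov, Lee, Musco, Musco and Sidford [KLMMS14] gave a sketch of size $\tilde O(n/\epsilon^2)$. Kapralov et al. [KMM+20] reduced its decoding time to nearly linear. That is the closest earlier result, and it yields $\tilde O(n)$ time per update for constant $\epsilon$. The recent turnstile cut sparsifier of Lin, Mirrokni and Woodruff [LMW26] is likewise recovered in nearly linear time.

On the dynamic side, Abraham et al. [ADKKP16] achieve polylogarithmic update time, and this now holds against adaptive adversaries [ASR26]. These algorithms store the graph. Small space and fast updates are known together when there are no deletions; see [GKP+26a].

One might try to run the decoder of [KMM+20] on a dynamic effective-resistance oracle. However, the fully dynamic bound for such oracles is $n^{2/3+o(1)}$ per operation [CGH+20], and the recent subpolynomial bound is for insertions only [GKP+26b]. An oracle would also not say which of the *unstored* edges to ask about.

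### 1.4 Overview of our techniques

Recent insertions can be stored explicitly, so the difficulty lies in deletions. They raise the effective resistance of edges that exist only inside the sketch, and these edges must be found at once. A sketch reveals an edge $e$ if we supply a *test function* that has a noticeable share of its energy on $e$.

Indicators of cuts are not good enough. Take $n^{2/3}$ layers of $n^{1/3}$ vertices, join consecutive layers completely, and add one edge between the two ends (compare [FKN21]). That edge has constant resistance, although every cut through it is large. It is exposed by a function that rises gradually along the layers.

We maintain $\tilde O(n)$ such functions in a *smooth hierarchy*. It is modelled on the boundary-linked expander hierarchy of Goranci, Räcke, Saranurak and Tan [GRST21]. We replace cuts by gradual ramps, and expansion by a Poincaré inequality. The result is a multilevel frame in the spirit of Bramble, Pasciak and Xu [BPX90], but for arbitrary graphs. Maintaining it takes three ideas.

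1. Functions change only by splitting in two. The position of each ramp is geometrically distributed, as in low-diameter decompositions [LS93]. This keeps overlaps small, so each vertex is affected only $\tilde O(1)$ times.
2. Failures of the Poincaré inequality are detected by two local potentials. They are $\ell_2$ diffusions [FWY20], used much as flows are used in expander trimming [SW19].
3. The algorithm sees only a changing sample of the graph and adapts to it, so a ramp might be cheap on the sample and expensive on the graph. We exclude this by a union bound over whole histories. This is a description-length argument of the kind used in adaptive data analysis [DFH+15].

Samples require test functions, and test functions require samples. We break this circle with the regularization chain of [LMP13, KLMMS14].

### 1.5 Roadmap

Section 2 defines smooth hierarchies and shows that they estimate resistances. Section 3 obtains samples from test functions. Section 4 obtains test functions from samples. Section 5 combines the two and proves Theorem 1.1. Sections 6 and 7 contain extensions and open problems.

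## 2 Notations and Preliminaries

We assume that $n$ is large and that $\epsilon\ge1/n$; otherwise we store the graph. Both $\tilde O(\cdot)$ and $\lesssim$ hide polylogarithmic factors whose exponent depends only on $\delta$. "With high probability" (w.h.p.) means with probability $1-n^{-c'}$ for any desired constant $c'$. Let $\Lambda$ be the largest power of $4$ that is at most $n^{\delta/25}$, and let $M=n\Lambda^4$. All stored numbers have polylogarithmically many bits.

Every edge $e=(u,v)$ has a fixed orientation, and $\nabla_ef=f(u)-f(v)$. Its *effective resistance* in $J$ is $R_J(e)=\max_f(\nabla_ef)^2/\mathcal E_J(f)$. For a measure $\mu$ we put $\|f\|_\mu^2=\sum_x\mu(x)f(x)^2$ and $\mathrm{Var}_\mu(f)=\min_a\|f-a\|_\mu^2$. The map $\mathrm{clip}$ sends a real number to the nearest point of $[0,1]$.

### 2.1 Three basic properties

Let $\lambda_0\in[n,2n)$ be a power of two and let $\lambda_\ell=2^{-\ell}\lambda_0$. Let $\ell^*=O(\log n)$ be the first index with $\lambda_{\ell^*}\le1/n$. The graph $F^\ell$ is $G$ together with a new vertex $o$, joined to every vertex by a *star edge* of weight $\lambda_\ell$. Write $R^\ell$ for resistance in $F^\ell$.

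**Lemma 2.1.** *Every edge $e$ of $G$ satisfies $R^\ell(e)\ge1/(3n)$, $R^0(e)\le2/n$, $R^{\ell+1}(e)\le2R^\ell(e)$ and $R_G(e)\le2R^{\ell^*}(e)$.*

*Proof.* The indicator of an endpoint has energy at most $3n$. The second bound uses the path through $o$. The third holds because energies drop by at most a factor $2$. For the fourth, take $f$ with values in $[0,1]$, $\nabla_ef=1$ and $\mathcal E_G(f)=1/R_G(e)\ge1$, and set $f(o)=0$. The star adds at most $1$ to its energy. ∎

**Lemma 2.2.** *Under deletions from $G$, the values $R^\ell(e)$ never decrease. Their sum over the edges of $G$, each taken at the last time the edge is present, is $O(n\log n)$.*

*Proof.* Energies only decrease. For the sum we use the determinant potential of [CMP16]. Remove the row and column of $o$ from the Laplacian. The determinant lies between $(2n)^{-n}$ and $(4n)^n$, and deleting $e$ multiplies it by $1-R^\ell(e)\le\exp(-R^\ell(e))$. The surviving edges contribute at most $n$, by Foster's theorem. ∎

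The next lemma contains discrete forms of the Picone and Caccioppoli inequalities.

**Lemma 2.3.** *Let a weighted graph have Laplacian $L$ and energy $Q$, and let $f$ be any function on it.*

*(a) If $\psi>0$, then $\sum_xf(x)^2(L\psi)(x)/\psi(x)\le Q(f)$.*

*(b) If $0\le\chi\le1$ and $L\chi\ge-\nu$ for a measure $\nu$, then $Q((1-\chi)f)\le10\,Q(f)+4\|f\|_\nu^2$.*

*Proof.* (a) The left side equals $\sum_ew_e\nabla_e\psi\,\nabla_e(f^2/\psi)$. By AM–GM, each term is at most $w_e(\nabla_ef)^2$.

(b) Let $\langle g\rangle$ be the average of $g$ over the two ends of an edge, so that $\nabla(gh)=\langle g\rangle\nabla h+\langle h\rangle\nabla g$. Put $I=\sum_ew_e(\nabla_e\chi)^2\langle f^2\rangle$. Pairing $L\chi$ with $(1-\chi)f^2$ gives
$$-\|f\|_\nu^2\le-I+2\sum_ew_e|\nabla_e\chi|\,|\langle f\rangle|\,|\nabla_ef|\le-I/2+2Q(f).$$
So $I\le4Q(f)+2\|f\|_\nu^2$. Finally, $Q((1-\chi)f)\le2Q(f)+2I$. ∎

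### 2.2 Smooth hierarchies

Fix $F=F^\ell$, with weights $w_e$, energy $\mathcal E$ and resistances $R$. For a family of functions $\varphi_x$ we abbreviate $\nabla_e\varphi_x$ to $\nabla_ex$. An edge *touches* $x$ if $\varphi_x$ is nonzero at one of its ends.

**Definition 2.4.** A *frame* for $F$ is a family of functions $\varphi_x$ with numbers $D_x\ge\mathcal E(\varphi_x)$. Every vertex must lie in $\tilde O(1)$ supports, and every edge $e$ of $G$ must satisfy
$$R(e)\le\Lambda^2\max_{x:\,D_x>0}(\nabla_ex)^2/D_x .$$

We build frames in levels. Put $W_j=16n^2\Lambda^{-j/2}$ and $\omega_j=W_j/M$. Let $d=O(1/\delta)$ be the least index with $W_d\le n^{-4}$. Let $z$ be a large constant multiple of $\log n$, and let $\kappa=\tilde O(1)$ be a power of two with $\kappa\ge2(z+1)^d$.

Level $j$ is a set $V_j$ of *nodes* $x$, whose functions $\varphi_x\ge0$ sum to $1$. Level $0$ consists of the vertex indicators. The nodes of level $j+1$ are also called *patches*. They are given by weights $\pi_X(x)\ge0$ with $\sum_X\pi_X(x)=1$, through
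$$\varphi_X=\sum_{x\in V_j}\pi_X(x)\varphi_x .$$
We identify $X$ with the set $\{x:\pi_X(x)>0\}$. The *variation* of an edge is $a_j(e)=\sum_{x\in V_j}|\nabla_ex|$.

Each level $j<d$ comes with a $\frac12$-sparsifier $K_j$ of $F$, with weights $\hat w_e$. For $x\in V_j$ and a patch $X\ni x$, define
$$\mathrm{vol}(x)=\sum_{e\in K_j\text{ touching }x}\big(\hat w_e(\nabla_ex)^2+\omega_j\big),$$
$$\mu_X(x)=\frac{\mathrm{vol}(x)}\Lambda+\sum_{e\in K_j}\hat w_e\min\{|\nabla_ex|,|\nabla_eX|\}^2,$$
$$Q_X(g)=\frac1\kappa\sum_{e\in K_j}\hat w_e\sum_{\{x,y\}\subseteq X}\min\{|\nabla_ex|,|\nabla_ey|\}^2\,(g(x)-g(y))^2 .$$
Thus $Q_X$ is the energy of a weighted multigraph on $X$, the *patch graph*. The second term of $\mu_X$ measures the boundary of the patch.

**Definition 2.5.** Levels $0,\dots,d$ form a *smooth hierarchy* if the following hold.

- **(H1)** Every node lies in at most $z+1$ patches.
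- **(H2)** $\mathrm{Var}_{\mu_X}(g)\lesssim Q_X(g)$ for every patch $X$ and every $g$.
- **(H3)** $\sum_{e\in F}w_ea_j(e)^2\le W_j$ for every $j$.

By (H1), an edge touches at most $\kappa$ nodes per level. Hence the weighted degree in a patch graph satisfies
$$\deg(x)\le\mathrm{vol}(x),\qquad\text{and also}\qquad\mathrm{vol}(x)/\Lambda\le\mu_X(x)\le2\,\mathrm{vol}(x),\qquad\mathrm{vol}(x)\ge\omega_j. \tag{1}$$

**Theorem 2.6.** *In a smooth hierarchy, the functions of levels $0,\dots,d-1$ form a frame, with $D_x=2\mathcal E_{K_j}(\varphi_x)$ for $x\in V_j$.*

*Proof.* Clearly $\mathcal E(\varphi_x)\le D_x\le2\,\mathrm{vol}(x)$. Fix a function $f$. Put $g_x=f(x)$ on level $0$, and let $g_X$ be the $\mu_X$-mean of the values $g_x$, $x\in X$. For a $\frac12$-sparsifier $K$ with weights $\hat w_e$, define
$$S_j=\sum_{x\in V_j}\mathcal E\big(\varphi_x\cdot(f-g_x)\big),\qquad S_j^K=\sum_{e=(u,v)\in K}\hat w_e\sum_{x\in V_j}(\nabla_ex)^2(f(u)-g_x)^2 .$$
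We have $\nabla_e(\varphi_x\cdot(f-g_x))=(\nabla_ex)(f(u)-g_x)+\varphi_x(v)\nabla_ef$ and $\sum_x\varphi_x(v)^2\le1$. So each of $S_j$ and $S_j^K$ is at most a constant times the other, plus $O(\mathcal E(f))$.

We show by induction that $S_j\lesssim\mathcal E(f)$. We have $S_0=0$. Assume the bound for $j$ and take $K=K_j$. Since $(g_x-g_y)^2\le2(f(u)-g_x)^2+2(f(u)-g_y)^2$, (H1) gives $\sum_XQ_X(g)\lesssim S_j^K$. Then (H2) yields
$$\sum_X\sum_{x\in X}\mu_X(x)(g_x-g_X)^2\lesssim\mathcal E(f). \tag{2}$$
For an edge $e$ and a patch $X$, choose $x\in X$ maximizing $|\nabla_ex|$. Then $|\nabla_eX|\le\kappa|\nabla_ex|$, and so
$$(\nabla_eX)^2(f(u)-g_X)^2\le2\kappa^2\Big[(\nabla_ex)^2(f(u)-g_x)^2+\min\{|\nabla_ex|,|\nabla_eX|\}^2(g_x-g_X)^2\Big].$$
Summing and using (2) gives $S_{j+1}^K\lesssim\mathcal E(f)$. This completes the induction.

Let $f_j=\sum_{x\in V_j}g_x\varphi_x$, so that $f_0=f$. Then $f_j-f_{j+1}=\sum_{x\in V_j}c_x\varphi_x$, where $c_x=\sum_X\pi_X(x)(g_x-g_X)$. By (1) and (2), $D_xc_x^2\lesssim\Lambda\,\mathcal E(f)$.

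Now let $e\in G$, and choose $f$ with $(\nabla_ef)^2=R(e)\mathcal E(f)$. All $g_x$ lie between $\min f$ and $\max f$. The star edges give $(\max f-\min f)^2\le4n\,\mathcal E(f)$. By (H3) and Lemma 2.1,
$$(\nabla_ef_d)^2\le4nW_d\,\mathcal E(f)\le(\nabla_ef)^2/4 .$$
Therefore $|\nabla_ef|\le2\sum_{j<d}\sum_{x\in V_j}|c_x|\,|\nabla_ex|$. This sum has at most $d\kappa$ nonzero terms, so $R(e)\lesssim\Lambda\max_x(\nabla_ex)^2/D_x$. ∎

### 2.3 Hashing, sparse recovery and expanders

A *hash* gives each vertex pair $e$ a value $r_e$, uniform on a fine dyadic grid in $(0,1]$. The values are $n\Lambda$-wise independent. We use a random polynomial over a field of size $2^{O(\log n)}$. For every constant $\gamma>0$, a polynomial of degree $k$ over such a field can be preprocessed in time and space $\tilde O(k^{1+\gamma})$ and then evaluated in polylogarithmic time [KU11]. So a hash needs $O(n^{1+\delta/2})$ bits and $\tilde O(1)$ time per evaluation.

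**Lemma 2.7** (CountSketch [CCF02] with bit tests). *For each $k$ there is a random linear map on $\mathbb R^{n^2}$ with $\tilde O(k)$ rows, $\tilde O(1)$ nonzeros per column and an $\tilde O(1)$-bit description, with the following property. Fix $\theta>0$ and a vector $y$ whose squared norm, apart from $k$ coordinates, is at most $k\theta$. From $\theta$ and the image of $y$ we can w.h.p. list, in $\tilde O(k)$ time, nonzero coordinates of $y$ that include every $e$ with $y_e^2>\theta$.*

*Proof.* Hash the coordinates into $O(k\log n)$ buckets with random signs, pairwise independently. In each bucket store the signed sum. For each bit position, also store the signed sum over the coordinates whose name has that bit set.

Fix $e$. With probability $3/4$, no other exceptional coordinate shares its bucket, and by Chebyshev's inequality the other coordinates contribute at most $\sqrt\theta/4$ to each of these sums. If $y_e^2>\theta$, the sums then spell its name. Repeat $O(\log n)$ times. Medians estimate all coordinates within $\sqrt\theta/4$. Keep the names whose estimate exceeds $\sqrt\theta/2$ in absolute value. ∎

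**Lemma 2.8** [SW19]. *Given a multigraph with $m$ edges and a parameter $\gamma$, in time $O(m\log^4m/\gamma)$ one can w.h.p. partition its vertices so that $O(\gamma m\log^3m)$ edges cross between parts and each part induces conductance at least $\gamma$. Conductance is measured with the original degrees.*

### 2.4 Concentration bounds

**Lemma 2.9.** *If $k\ge4$ is even and $Y$ is a sum of $k$-wise independent variables in $[0,1]$, then $\Pr[\,|Y-\mathbb EY|>\mathbb EY/2+20k\,]\le2^{-k}$.*

This follows from the bound $\Pr[|Y-\mathbb EY|\ge A]\le8((k\,\mathbb EY+k^2)/A^2)^{k/2}$ of [BR94].

**Lemma 2.10** [SS11, DMVZ20]. *Keep each edge with a probability $p_e\ge\min\{1,Cw_eR(e)\epsilon^{-2}\log n\}$, for a large constant $C$, and give it weight $w_e/p_e$. The result is w.h.p. an $\epsilon$-sparsifier. It suffices that the choices be $\Theta(\log n)$-wise independent.*

## 3 A Streaming Algorithm for Sampling Edges

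In Sections 3 and 4 the graph undergoes deletions only, and $G_t$ denotes it after $t$ deletions. Suppose that a frame for $F^\ell$ is being maintained. For a parameter $\Theta\ge\log n$, let $p_e(t)$ be the least power of two that is at least
$$\min\Big\{1,\ \max_{s\le t}\ \max_x\ 2\Theta\Lambda^2(\nabla_ex)^2/D_x\Big\},$$
where the inner maximum uses the frame at time $s$. Given a hash $r$, the *sample* is $\{e\in G_t:r_e\le p_e(t)\}$, with weights $1/p_e(t)$.

**Theorem 3.1.** *There is a linear sketch of $G$, consisting of a hash and $\tilde O(n\Lambda^2\Theta)$ further bits, with $\tilde O(1)$ update time and the following property. Suppose that the frame is independent of the sketch's randomness. Suppose also that in total $\tilde O(n)$ values $\varphi_x(v)$ and $\tilde O(M)$ numbers $D_x$ are set or changed. Then $p_e(t)\ge\min\{1,2\Theta R^\ell_t(e)\}$, and w.h.p.:*

- *only $\tilde O(n\Lambda^2\Theta)$ edges ever enter the sample;*
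- *the sample can be maintained in total time and additional space $\tilde O(M\Lambda^2\Theta)$, plus $\tilde O(1)$ time per deletion.*

*Proof.* The lower bound on $p_e(t)$ is the frame property. Since $(\nabla_ex)^2/D_x\le R_s^\ell(e)\le R_t^\ell(e)$, we also have $p_e(t)\le4\Theta\Lambda^2R_t^\ell(e)$. Lemmas 2.2 and 2.9 now bound the number of sampled edges. By Lemma 2.1, $p_e(t)=2^{-i}$ for some $0\le i\le\log_2(3n)$.

**The sketch.** For each such $i$ and each vertex $v$, let $y_v^i$ have entry $\nabla_e\mathbf 1_v$ at each $e\in G$ with $r_e\le2^{-i}$, and zero elsewhere. Store the images of these vectors under the map of Lemma 2.7, with $k=O(\Lambda^2\Theta)$.

For each $x$ we also maintain the image of $y_x^i=\sum_v\varphi_x(v)y_v^i$. The entries of this vector are $\nabla_ex$. A deletion touches $\tilde O(1)$ functions and costs $\tilde O(1)$. A change of one value $\varphi_x(v)$ costs $\tilde O(k)$.

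**Decoding.** Whenever $\varphi_x$ or $D_x$ has been set or changed, decode each $y_x^i$ with $\theta=2^{-i}D_x/(4\Theta\Lambda^2)$. Skip $x$ if $D_x=0$.

Lemma 2.7 applies, for the following reason. At most $2^i\cdot4\Theta\Lambda^2$ edges of $G_t$ have $(\nabla_ex)^2>\theta$, and by Lemma 2.9 at most $k$ of them have $r_e\le2^{-i}$. The other entries of $y_x^i$ have squares at most $\theta$, with expected sum at most $4\Theta\Lambda^2\theta$. So their sum is at most $k\theta$ w.h.p.

For each listed edge, compute $2\Theta\Lambda^2(\nabla_ex)^2/D_x$ exactly, cap it at $1$, and round it up to a power of two. If the result is at least $r_e$, keep the edge, together with the largest result found for it so far.

If $r_e\le p_e(t)=2^{-i}$, consider the first time at which some $x$ attains this rounded value. Then $(\nabla_ex)^2>\theta$ and $x$ is decoded, so $e$ is listed. Hence we hold exactly the sample, with the correct weights. There are $\tilde O(M)$ decodings, each costing $\tilde O(k)$. ∎

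## 4 A Dynamic Algorithm for Smooth Hierarchies

Let $F=F^\ell$ undergo deletions of edges of $G$. A *schedule* consists of powers of two $p_e(t)\in[1/(3n),1]$ that are nondecreasing in $t$, equal $1$ on star edges, and satisfy $p_e(t)\ge\min\{1,\Lambda w_eR_t(e)\}$. In particular, for every $f$,
$$p_e(t)<1\quad\Longrightarrow\quad w_e(\nabla_ef)^2/p_e(t)\le\mathcal E_t(f)/\Lambda. \tag{3}$$
With a hash $r$, a schedule defines the sample $\{e\in F_t:r_e\le p_e(t)\}$, with weights $\hat w_e(t)=w_e/p_e(t)$. By Lemma 2.10, this is w.h.p. a $\frac12$-sparsifier at all times.

**Theorem 4.1.** *Fix a deletion sequence and a schedule. Let $K_0,\dots,K_{d-1}$ be samples with independent hashes, and suppose that at most $M$ edges ever enter each of them. Given only the changes to these samples, we can w.h.p. maintain a smooth hierarchy in total time and space $\tilde O(n\Lambda^{22})$. In total, $\tilde O(n)$ values $\varphi_x(v)$ and $\tilde O(M)$ numbers $D_x$ are set or changed.*

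The proof occupies the rest of this section. After each deletion we repair the levels in increasing order. Level $j+1$ reads only level $j$, the sample $K_j$ and its own coins. In particular, level $j$ is independent of the hash of $K_j$.

Let $\tau=\Lambda^{-3}$, and let $\bar a_j(e)$ be the largest value of $a_j(e)$ while $e$ is present. We prove the following by induction on $j$.

- **(I1)** Level $j$ changes only by *splits*. A split replaces a function by two nonnegative functions with the same sum. One of them, the *small child*, gets a new name.
- **(I2)** All values on level $j$ are multiples of $\tau^{zj}$. Each vertex lies in at most $(z+1)^j$ supports, and lies in the support of the small child in $\tilde O(1)$ splits.
- **(I3)** $\sum_{e\in F_0}w_e\bar a_j(e)^2\le W_j$.

These hold for level $0$, which never changes. From now on we condition on the whole evolution of level $j$ and construct level $j+1$. We write $W,\omega,K$ for $W_j,\omega_j,K_j$.

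Level $j+1$ starts as a single patch with $\pi\equiv1$. When a node of level $j$ splits, both children inherit its weights $\pi_X$. This leaves every $\varphi_X$ unchanged.

### 4.1 Splitting a patch

Let $\beta=\lceil\log_2(n+1)+zd\log_2(1/\tau)\rceil$ and $\eta=1/(8\beta)$. Let $1/\Delta$ be a power of two that is a large constant multiple of $\beta\log n$. Let $H\ge4$ be a polylogarithmic power of two, to be fixed in Section 4.5.

The *ramps* of a function $h:X\to\{0,\tau,2\tau,\dots,1\}$ are the functions $q=\mathrm{clip}((h-i\Delta)/\Delta)$ for $0\le i<1/\Delta$. We call $h$ a *splitter* if it takes both values $0$ and $1$, and every ramp satisfies
$$Q_X(q)\le\frac2{H\Delta^2}\min\{\mu_X(q>0),\ \mu_X(q<1)\}. \tag{4}$$
If $h$ is a splitter, so is $1-h$. Put $\mathrm{size}(x)=\sum_v\varphi_x(v)$, so that $\mathrm{size}(X)=\sum_x\pi_X(x)\,\mathrm{size}(x)$.

> **SPLIT$(X,h)$**
> 1. If the nodes with $h>1/2$ contribute more than half of $\mathrm{size}(X)$, replace $h$ by $1-h$.
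> 2. Draw an integer $i\ge0$ with probability $\eta(1-\eta)^i$. Let $q=\mathrm{clip}((h-1+(i+1)\Delta)/\Delta)$.
> 3. Create the small child $X'$ with $\pi_{X'}=q\,\pi_X$. Replace $\pi_X$ by $(1-q)\pi_X$.

W.h.p. $i<1/(2\Delta)$. Then both children are nonempty, and $\mathrm{size}(X')$ is at most half the old size of $X$.

**Lemma 4.2.** *However the splitters are chosen, w.h.p. (H1) holds, level $j+1$ satisfies (I1) and (I2), and there are $\tilde O(n)$ splits.*

*Proof.* A *lineage* is a final node of level $j$ together with its ancestors. There are $\tilde O(n)$ lineages. A split *hits* a lineage if its current node $x$ lies in $X'$. It *duplicates* the lineage if moreover $q(x)<1$.

Let $i(x)$ be the least integer with $h(x)>1-(i(x)+1)\Delta$. A hit occurs exactly when $i\ge i(x)$, and a duplication requires $i=i(x)$. So, given the past, a hit is a duplication with probability at most $\eta$.

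Run the process up to and including the first split at which some lineage reaches $z$ duplications. Until then each $\pi_X(x)$ is a product of at most $z$ multiples of $\tau$. So all patch sizes lie in $[\tau^{zd},n+1]$. Sizes never grow, and they halve on passing to a small child. Hence each of the at most $z+1$ copies of a lineage has been hit at most $\beta$ times.

The probability that $z$ of its first $(z+1)\beta$ hits are duplications is at most $\binom{(z+1)\beta}z\eta^z\le2^{-z}$. By a union bound, w.h.p. no lineage ever reaches $z$ duplications. Each lineage then lies in at most $z+1$ patches and is hit at most $(z+1)\beta$ times.

Suppose a vertex $v$ lies in the support of a small child. Then the split hits one of the at most $(z+1)^j$ lineages whose final function is nonzero at $v$. This proves (I2). Every split hits some lineage, which bounds the number of splits. ∎

We keep the nodes of each patch in a search tree ordered by $h$, with partial sums of $\pi_X(x)\,\mathrm{size}(x)$. A split, including the update of $\varphi_X$ and $\varphi_{X'}$, then takes time $\tilde O(\sum_{x\in X'}|\mathrm{supp}\,\varphi_x|)$. The total is $\tilde O(n)$.

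### 4.2 Data structures

For each $e\in K$ and each node $x$ that it touches, we keep a *record* $(e,x)$ of *mass* $\hat w_e(\nabla_ex)^2+\omega$. A copy is kept in every patch containing $x$. The masses at $x$ sum to $\mathrm{vol}(x)$. A record accounts for patch-graph edges at $x$ of total weight at most its mass. It contributes at most twice its mass to $\mu_X(x)$.

We *renew* $e$ by removing all its records and creating the current ones. We do this when $e$ enters $K$, leaves $K$ or changes weight. We also do it when $e$ touches the small child of a split on level $j$ or $j+1$. No other event affects the data of $e$. Each edge is renewed $\tilde O(1)$ times, each time at cost $\tilde O(1)$.

**Lemma 4.3.** *W.h.p. $\tilde O(M)$ records are ever created, and their total mass is $\tilde O(W)$.*

*Proof.* The count is immediate, and $\omega M=W$. It remains to bound $\sum_eY_e$, where $Y_e$ is the maximum of $\hat w_e(t)a_j(e)^2$ over the times at which $e\in K$, or $0$ if there are none.

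The variable $Y_e$ depends only on $r_e$. Since $p_e$ takes $O(\log n)$ values, $\mathbb EY_e\lesssim w_e\bar a_j(e)^2$. By (3) and (I3), $Y_e\lesssim W$ always. Apply Lemma 2.9. ∎

The life of a patch $X$ is divided into *epochs*. A superscript $0$ refers to the start of the current epoch, and $B=\mathrm{vol}^0(X)$. Let $\mathrm{ch}(x)$ be the mass of the records at $x$ that were removed from or created in $X$ during the epoch. The epoch ends when $\sum_x\mathrm{ch}(x)>\Lambda^{-6}B$. The next one begins after the current renewals are complete.

In Sections 4.3 and 4.4 we fix a patch $X$. We write $\mu$ and $Q$ for $\mu_X$ and $Q_X$, and $L$ for the Laplacian of the patch graph.

### 4.3 Starting an epoch

**Lemma 4.4.** *In time $\tilde O(\Lambda^5B/\omega)$ we can w.h.p. find one of the following:*

*(a) a splitter $h$ with $\mu(h=0)\ge0.09\mu(X)$ and $\mu(h=1)\ge0.09\mu(X)$;*

*(b) a set $Z$ with $\mu(Z)\ge0.9\mu(X)$ such that $\mathrm{Var}_{\mu|Z}(f)\lesssim Q(f)+\|f\|_\mu^2/\Lambda$ for all $f$.*

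*Proof.* View $\mu$ as a diagonal matrix, and let $P=(\mu+HL)^{-1}\mu$. Consider the walk that stops at $x$ with probability $\mu(x)/(\mu(x)+H\deg(x))$, and otherwise follows an edge chosen proportionally to weight. Then $P(x,\cdot)$ is the law of its endpoint. By (1), the walk w.h.p. takes $\tilde O(\Lambda)$ steps.

The chain $P$ is reversible with respect to $\mu$. Its Dirichlet form satisfies
$$\mathcal D(f):=\tfrac12\sum_{x,y}\mu(x)P(x,y)(f(x)-f(y))^2=\min_g\big\{\|f-g\|_\mu^2+HQ(g)\big\}, \tag{5}$$
with the minimum attained at $g=Pf$. In particular, $\mathcal D(f)\le HQ(f)$ and $\mathcal D(f)\le\|f\|_\mu^2$.

Draw $m=\lceil\Lambda^3\mu(X)/\min_x\mu(x)\rceil=O(\Lambda^4B/\omega)$ independent pairs $(x,y)$, with $x$ proportional to $\mu$ and $y\sim P(x,\cdot)$. They form a multigraph $J$, in which a pair $(x,x)$ adds $2$ to the degree of $x$. Let $\rho=\mu(X)/(2m)$.

Relative to $\|f\|_\mu^2$, each term of $\rho\,\mathcal E_J$ has norm at most $\Lambda^{-3}$, and the sum has mean $\mathcal D$. So the scalar and matrix Bernstein inequalities [Tro12] give, w.h.p.,
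$$\rho\deg_J(x)=(1\pm1/\Lambda)\mu(x)\quad\text{for all }x,\qquad|\rho\,\mathcal E_J(f)-\mathcal D(f)|\le\|f\|_\mu^2/\Lambda\quad\text{for all }f. \tag{6}$$
Apply Lemma 2.8 to $J$, with $\gamma$ a small constant times $\log^{-3}n$, so that at most $10^{-4}m$ edges cross. Suppose some part $Z$ has $\mu(Z)\ge0.9\mu(X)$. Cheeger's inequality gives $\mathrm{Var}_{\deg_J|Z}(f)\lesssim\mathcal E_J(f)$, and (b) follows from (5) and (6).

Otherwise some union $S$ of parts has $0.1\le\mu(S)/\mu(X)\le0.9$. By (6), $\mathcal D(\mathbf 1_S)\le10^{-4}\mu(X)$. Let $g=P\mathbf 1_S$. By (5), $Q(g)\le10^{-4}\mu(X)/H$, and $|g-\mathbf 1_S|\le0.3$ outside a set of measure $0.002\mu(X)$.

Compute $g$ within $\tau/3$ by simulating $\tilde O(\Lambda)$ steps of the walk through matrix–vector products. Round $\mathrm{clip}(3g-1)$ to the grid, obtaining $h$. Then $h$ has the measures claimed in (a), and
$$Q(h)\le18Q(g)+16\tau^2B\le\mu(X)/(100H).$$
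Every ramp has $Q(q)\le Q(h)/\Delta^2$, so (4) holds. ∎

In case (a) we call SPLIT. This ends the epoch, because the small child has volume $\Omega(B/\Lambda)$ and all its records are renewed. In case (b) we keep $Z$ for the rest of the epoch.

### 4.4 Handling updates during an epoch

We use a relaxation routine for a function $\psi:X\to\{0,\tau,\dots,1\}$ and *loads* $b$ with $|b(x)|\le2\,\mathrm{vol}(x)$.

> **RELAX$(\psi,b)$.** While one of these moves is possible, perform it.
> - If $\psi(x)<1$ and $(L\psi)(x)<b(x)-\tau\,\mathrm{vol}(x)$, raise $\psi(x)$ by $\tau$.
> - If $\psi(x)>0$ and $(L\psi)(x)>b(x)+\tau\,\mathrm{vol}(x)$, lower $\psi(x)$ by $\tau$.

Call $x\in X$ *dirty* if $\mathrm{ch}(x)\ge\Lambda^{-2}\mathrm{vol}^0(x)$; new nodes are dirty. Let $T$ be the set of dirty nodes. We maintain two functions $\chi$ and $h$. Both are $0$ at the start of the epoch and on each new node. After every change we do the following.

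1. Relax $\chi$, with load $2\,\mathrm{vol}$ on $T$ and $-\Lambda^{-2}\mathrm{vol}$ elsewhere. Let $U=\{\chi>0\}$ and $Z'=(Z\cap X)\setminus U$.
2. Relax $h$, with load $(\mu-4\mu\mathbf 1_{Z'})/H$.
3. If $\max h=1$, call SPLIT$(X,h)$.

We repeat this, starting new epochs where needed, until no patch has anything left to do.

**Lemma 4.5.** *After step 2, if $\max h=1$ then $h$ is a splitter. Otherwise $X$ satisfies (H2).*

*Proof.* **The set $Z'$ is large.** Since $L\chi\le\deg\le\mathrm{vol}$, relaxation forces $\chi=1$ on $T$. It also gives $L\chi\ge-2\Lambda^{-2}\mathrm{vol}$ everywhere, and $L\chi\le-\Lambda^{-2}\mathrm{vol}/2$ on $U\setminus T$.

As $\chi$ vanishes outside $U$, we have $\sum_{x\in U}(L\chi)(x)\ge0$. Hence $\mathrm{vol}(U\setminus T)\le2\Lambda^2\mathrm{vol}(T)$. Since $\mathrm{vol}(T)\le2\Lambda^{-4}B$, we get $\mathrm{vol}(U)\le6\Lambda^{-2}B$.

Outside $T$ we have $|\mu-\mu^0|\le2\,\mathrm{ch}\le2\mu^0/\Lambda$. Also $\mu(X)$ has changed by a factor $1+o(1)$ since the epoch began, and is $\Omega(B/\Lambda)$. It follows that
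$$\mu(X\setminus Z')\le\mu(X)/8. \tag{7}$$
Note also that $\tau\,\mathrm{vol}\le\mu/(2H)$.

**Case $\max h=1$.** On $S=\{h>0\}$ we have $Lh\le(\frac32\mu-4\mu\mathbf 1_{Z'})/H$, and the sum of $Lh$ over $S$ is nonnegative. So $\mu(S\cap Z')\le\frac38\mu(S)$. By (7), $\mu(S)\le\mu(X)/5$. In particular, $h$ takes the value $0$.

For a ramp $q$, each edge difference of $q$ has the same sign as that of $h$ and is at most $1/\Delta$ times as large. Thus
$$Q(q)\le\frac1\Delta\sum_xq(x)(Lh)(x)\le\frac3{2H\Delta}\,\mu(q>0).$$
Since $\mu(q>0)\le\mu(S)\le\mu(X\setminus S)\le\mu(q<1)$, this proves (4).

**Case $\max h<1$.** Now $Lh\ge(\frac12\mu-4\mu\mathbf 1_{Z'})/H$ everywhere. Lemma 2.3(a) with $\psi=1+h$ gives, for all $f$,
$$\|f\|_\mu^2\le4HQ(f)+16\|f\|_{\mu|Z'}^2. \tag{8}$$
Shift $f$ so that its $\mu^0$-mean on $Z'$ is zero. Let $\hat f=(1-\chi)f$, extended by zero to the nodes that have left $X$. Then $\hat f$ vanishes on $T$ and equals $f$ on $Z'$.

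Each patch-graph edge from the start of the epoch is either still present or has had the records at both its ends removed. Together with Lemma 2.3(b), this gives
$$Q^0(\hat f)\le Q(\hat f)+2\sum_{x\in X\setminus T}\mathrm{ch}(x)\hat f(x)^2\le10\,Q(f)+O(\Lambda^{-2})\|f\|_{\mathrm{vol}}^2\le10\,Q(f)+O(1/\Lambda)\|f\|_\mu^2 .$$
By Lemma 4.4(b), which holds for the data at the start of the epoch,
$$\|f\|_{\mu|Z'}^2\le2\,\mathrm{Var}_{\mu^0|Z}(\hat f)\lesssim Q(f)+\|f\|_\mu^2/\Lambda .$$
Substitute this into (8). The term $\tilde O(1/\Lambda)\|f\|_\mu^2$ is absorbed on the left, and (H2) follows. ∎

**Analysis of the update time.** For RELAX use the potential $\Phi=\frac12Q(\psi)-\sum_xb(x)\psi(x)$. It starts at $0$ and is at least $-4B$ throughout the epoch. By (1), a move at $x$ lowers $\Phi$ by at least $\tau^2\mathrm{vol}(x)/2$. The move costs $\tilde O(\mathrm{vol}(x)/\omega)$ time, since $x$ has at most $\mathrm{vol}(x)/\omega$ records.

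For $\chi$, renewals and nodes becoming dirty raise $\Phi$ by $O(B)$ in total. So the volumes of all moves of $\chi$ sum to $O(\Lambda^6B)$. A move of $\chi$ at $x$ changes the load for $h$ by $O(\mathrm{vol}(x))$. So the volumes of the moves of $h$ sum to $O(\Lambda^{12}B)$. An epoch therefore costs $\tilde O(\Lambda^{12}B/\omega)$.

A finished epoch has seen changes of mass at least $\Lambda^{-6}B$. An unfinished epoch has $B\le2\,\mathrm{vol}(X)$ at the end. By Lemma 4.3, the values $B$ of all epochs sum to $\tilde O(\Lambda^6W)$. The total time is $\tilde O(\Lambda^{18}W/\omega)=\tilde O(n\Lambda^{22})$.

### 4.5 Bounding the variation

It remains to prove (I3) for level $j+1$. This concerns all edges of $F$, whereas (4) controls only the sample. **No factor hidden in this subsection depends on $H$.**

Consider a split $\sigma$ of a patch $X$ at time $t_\sigma$, with ramp $q$. For an edge $e$ present at that time, put
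$$c_\sigma(e)=\sum_{\{x,y\}\subseteq X}\min\{|\nabla_ex|,|\nabla_ey|\}^2(q(x)-q(y))^2 .$$
Put $c_\sigma(e)=0$ if $e$ has already been deleted. In any case $c_\sigma(e)$ vanishes unless $e$ touches the small child, so it is nonzero for only $\tilde O(1)$ splits.

**Lemma 4.6.** *While $e$ is present, $a_{j+1}(e)^2\lesssim\sum_\sigma c_\sigma(e)$, where the sum is over the splits so far.*

*Proof.* Initially $a_{j+1}(e)=0$, and only splits on level $j+1$ change it. At a split, let $x^*\in X$ maximize $|\nabla_ex|$, and set
$$\zeta=\sum_{x\in X}(q(x)-q(x^*))\,\pi_X(x)\nabla_ex .$$
The two children have differences $q(x^*)\nabla_eX+\zeta$ and $(1-q(x^*))\nabla_eX-\zeta$ across $e$. So $a_{j+1}(e)$ grows by at most $2|\zeta|$. By the choice of $x^*$, we have $\zeta^2\le\kappa\,c_\sigma(e)$. Now apply Cauchy–Schwarz to the $\tilde O(1)$ nonzero increments. ∎

Let $r$ be the hash of $K$, and define
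$$\xi_e(t)=\frac{\mathbf 1[r_e\le p_e(t)]}{p_e(t)},\qquad\bar\xi_e(t)=\sum_{i\ge0:\ 2^{-i}\ge p_e(t)}2^i\,\mathbf 1[r_e\le2^{-i}].$$
Then $\mathbb E\,\xi_e(t)=1$ and $\mathbb E\,\bar\xi_e(t)=O(\log n)$. For all $s\ge t$ we have $\xi_e(s)\le\bar\xi_e(t)\le2/p_e(t)$. We compare three totals:
$$C=\sum_{\sigma,e}w_ec_\sigma(e),\qquad C_K=\sum_{\sigma,e}\xi_e(t_\sigma)w_ec_\sigma(e),\qquad\bar C=\sum_{\sigma,e}\bar\xi_e(t_\sigma)w_ec_\sigma(e).$$
They measure the cost of the splits on the graph, on the current sample, and on all current and future sampled edges. The splits depend on $r$, so concentration cannot be applied directly.

**Lemma 4.7.** *W.h.p. $C\lesssim C_K+W/\Lambda$ and $\bar C\lesssim C+W/\Lambda$.*

*Proof.* Terms with $p_e(t_\sigma)=1$ are equal in all three totals, so we omit them. For a node $x$ of level $j$ at a given time, let
$$\mathrm{Vol}(x)=\sum_{e\in F_0\text{ touching }x}w_e\bar a_j(e)^2 .$$
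This number does not depend on $r$. It satisfies $\mathcal E_t(\varphi_x)\le\mathrm{Vol}(x)\le W$. It never increases along a lineage, because supports only shrink.

For a power of two $\Gamma\le W$, say that a pair $\{x,y\}$ has *class* $\Gamma$ if $\Gamma\le\min\{\mathrm{Vol}(x),\mathrm{Vol}(y)\}<2\Gamma$. By (I2), only $\tilde O(1)$ classes contribute. Fix one of them.

The *$\Gamma$-transcript* of an execution lists the tuple
$$(\text{index of }\sigma,\ t_\sigma,\ \text{name of }X,\ x,\ q(x))$$
for every split $\sigma$ and every $x$ in its small child with $\mathrm{Vol}(x)\ge\Gamma$. Patches are named by the index of the split that creates them. Each tuple has $O(\log n)$ bits.

Each edge touches nodes of small children $\tilde O(1)$ times. So the values $\mathrm{Vol}(x)$ over all tuples sum to $\tilde O(W)$. There are also only $\tilde O(n)$ tuples, by the proof of Lemma 4.2. Hence the transcript has $\tilde O(\min\{W/\Gamma,n\})$ bits.

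Call a transcript *admissible* if it obeys this length bound and each edge touches listed nodes in only $\tilde O(1)$ splits. The set of admissible transcripts does not depend on $r$.

If $\mathrm{Vol}(x)\ge\Gamma$, the same was true of all ancestors of $x$. So the transcript determines which patches contain $x$ at every moment. It also determines the value $q(x)$ in each split, since unlisted values are $0$. Therefore it determines the class-$\Gamma$ part of every $c_\sigma(e)$.

Fix an admissible transcript. The class-$\Gamma$ parts of $C_K$ and $\bar C$ are now sums over $e$ of variables that depend only on $r_e$. Each variable has $\tilde O(1)$ nonzero terms. Applying (3) to the node of smaller $\mathrm{Vol}$ in a pair shows that each term is at most $4\Gamma/\Lambda$. The mean of the first sum is the class-$\Gamma$ part of $C$, and the mean of the second is at most $O(\log n)$ times that.

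Apply Lemma 2.9 with an even $k=\tilde O(\min\{W/\Gamma,n\})$ that exceeds the transcript length by a large multiple of $\log n$. The hash has enough independence for this. Each sum deviates from its mean by at most half the mean plus
$$\tilde O(k\Gamma/\Lambda)=\tilde O(W/\Lambda).$$
By a union bound this holds w.h.p. for all admissible transcripts, including the one that occurs. Summing over the classes proves the lemma. ∎

**Proof of Theorem 4.1.** By (4),
$$C_K=\kappa\sum_\sigma Q_X(q)\lesssim\frac1H\sum_\sigma\mu_X(X'),$$
where all quantities are evaluated just before the split. We bound the two terms of $\mu_X$ separately.

A split renews all records of the nodes in $X'$. By Lemma 4.3, the first terms therefore sum to $\tilde O(W/\Lambda)$.

An edge $e$ contributes to the second terms in $\tilde O(1)$ splits. At time $t$ it contributes at most $\kappa\,\xi_e(t)w_ea_{j+1}(e)^2$. By Lemma 4.6 and $\xi_e(t)\le\bar\xi_e(t_\sigma)$ for $t_\sigma\le t$, these contributions sum to $\tilde O(\bar C)$. Lemma 4.7 now gives
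$$C_K\lesssim\frac1H\Big(\frac W\Lambda+\bar C\Big)\lesssim\frac1H\Big(\frac W\Lambda+C_K\Big).$$
Choose $H$ to be at least twice the hidden factor. Then $C_K\le W/\Lambda$. By Lemmas 4.6 and 4.7,
$$\sum_ew_e\bar a_{j+1}(e)^2\lesssim C\lesssim W/\Lambda .$$
For large $n$, the left side is thus at most $W\Lambda^{-1/2}=W_{j+1}$. This proves (I3) and completes the induction.

Conditions (H1), (H2) and (H3) follow from Lemma 4.2, Lemma 4.5 and (I3). The time was bounded in Section 4.4, and it also bounds the space. By (I2), $\tilde O(n)$ function values are set or changed. A number $D_x$ changes only together with a record, so this happens $\tilde O(M)$ times. ∎

## 5 Small Space and Fast Updates Together

Put $N=\lceil n\Lambda^{22}/\epsilon^2\rceil$. We first treat deletions.

**Lemma 5.1.** *There is a linear sketch of $\tilde O(N)+\tilde O(n^{1+\delta/2})$ bits, with $\tilde O(1)$ update time, that has the following property. Starting from the sketch of any fixed graph, we can w.h.p. maintain an $\epsilon$-sparsifier under any fixed sequence of deletions. This takes $\tilde O(N)$ total time and additional space, plus $\tilde O(1)$ time per deletion.*

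*Proof.* We keep independent sketches from Theorem 3.1. There are $d$ of them with $\Theta=\Lambda$ for each $\ell<\ell^*$, and one final sketch with $\Theta=C\epsilon^{-2}\log n$, where $C$ is the constant of Lemma 2.10.

By Lemma 2.1, the vertex indicators with $D_v=3n$ form a frame for $F^0$. Suppose we maintain a frame for $F^\ell$ using only sketches of smaller index. Apply Theorem 3.1 to the $d$ sketches of index $\ell$, and add the star edges of $F^{\ell+1}$ with probability $1$.

Since $R^{\ell+1}\le2R^\ell$, the probabilities form a schedule for $F^{\ell+1}$. This schedule is independent of the $d$ hashes. Each sample ever contains $\tilde O(n\Lambda^3)\le M$ edges. So Theorems 4.1 and 2.6 give a frame for $F^{\ell+1}$, which again meets the hypotheses of Theorem 3.1. The bounds are the same for every $\ell$, so nothing compounds along the chain.

Finally, apply the frame for $F^{\ell^*}$ to the last sketch. As $R_G\le2R^{\ell^*}$, Lemma 2.10 shows that its sample is an $\epsilon$-sparsifier of $G$ at all times. There are $O(\log n)$ hierarchies and samplers, and each costs $\tilde O(N)$. ∎

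**Proof of Theorem 1.1.** Divide the stream into phases of $N$ updates. At the start of a phase the sketch represents the current graph, and we start the algorithm of Lemma 5.1.

During the phase, inserted edges go into an explicit buffer. Deleting a buffered edge removes it from the buffer. Every other deletion is passed to Lemma 5.1. We output the maintained sparsifier together with the buffered edges at weight $1$. This is an $\epsilon$-sparsifier of the current graph.

At the end of the phase we add the buffered edges to the sketch and discard everything else. The initial graph and the deletions of each phase are fixed by the stream. So the hashes may be reused, and a union bound over the phases gives the success probability.

A phase takes $\tilde O(N)$ time. We charge this to the updates of the previous phase, or to preprocessing. The space is $\tilde O(N+n^{1+\delta/2})=O(n^{1+\delta}/\epsilon^2)$ bits. ∎

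## 6 Extensions

**Weighted graphs.** Suppose that the weights are polynomially bounded integers and that each update names an edge together with its weight. Run one copy of the algorithm for each bit position of the weights, and add the scaled outputs. The bounds of Theorem 1.1 still hold, after decreasing $\delta$ slightly.

The output changes $\tilde O(N)$ times per phase, and it does not depend on the coins of any algorithm that reads it. We may therefore feed it to another dynamic algorithm and restart that algorithm in each phase. Its memory is then bounded by its running time per phase. This gives the following two results.

**Corollary 6.1.** *For every constant $\delta>0$, an $\epsilon$-sparsifier with $\tilde O(n/\epsilon^2)$ edges can be maintained in $n^{1+\delta}\mathrm{poly}(1/\epsilon)$ space and $\mathrm{poly}(\log n,1/\epsilon)$ amortized update time.*

*Proof.* The algorithm of [ADKKP16, Theorem 4.1] maintains such a sparsifier in $\tilde O(\epsilon^{-2})$ amortized time against an oblivious adversary, for polynomially bounded weights. Run it on our output, using accuracy $\epsilon/3$ in both algorithms. ∎

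**Corollary 6.2.** *For every constant $\delta>0$, distance queries in a fully dynamic unweighted graph can be answered with stretch $n^{2/3+o(1)}$, using $O(n^{1+\delta})$ space and $n^{o(1)}$ amortized update and query time.*

*Proof.* The unweighted version of a $\frac1{20}$-sparsifier of an unweighted graph is an $\tilde O(n^{2/3})$-spanner [FKN21, Theorem 1]. Run on it the fully dynamic distance oracle of [KMP24]. That oracle has almost-linear initialization time, and $n^{o(1)}$ stretch, update time and query time. ∎

## 7 Open problems

Can the space be reduced to $\tilde O(n/\epsilon^2)$ while keeping polylogarithmic update time? Our frames estimate resistances only within $\mathrm{poly}(\Lambda)$, and each level loses a polylogarithmic factor, so a different analysis would be needed. Can the update time be made worst-case? Finally, smooth hierarchies may be useful when memory is plentiful, for instance for dynamic electrical flows under deletions.

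## References

- [ADKKP16] I. Abraham, D. Durfee, I. Koutis, S. Krinninger, R. Peng. On fully dynamic graph sparsifiers. FOCS 2016.
- [AGM12] K. J. Ahn, S. Guha, A. McGregor. Analyzing graph structure via linear measurements. SODA 2012.
- [ASR26] Adaptive sparsifier revisited: $(1\pm\epsilon)$-approximate, fast, and simple. arXiv:2612.15095.
- [BHNT15] S. Bhattacharya, M. Henzinger, D. Nanongkai, C. E. Tsourakakis. Space- and time-efficient algorithm for maintaining dense subgraphs on one-pass dynamic streams. STOC 2015.
- [BPX90] J. H. Bramble, J. E. Pasciak, J. Xu. Parallel multilevel preconditioners. Math. Comp., 1990.
- [BR94] M. Bellare, J. Rompel. Randomness-efficient oblivious sampling. FOCS 1994.
- [CCF02] M. Charikar, K. Chen, M. Farach-Colton. Finding frequent items in data streams. ICALP 2002.
- [CGH+20] L. Chen, G. Goranci, M. Henzinger, R. Peng, T. Saranurak. Fast dynamic cuts, distances and effective resistances via vertex sparsifiers. FOCS 2020.
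- [CKST19] C. Carlson, A. Kolla, N. Srivastava, L. Trevisan. Optimal lower bounds for sketching graph cuts. SODA 2019.
- [CMP16] M. B. Cohen, C. Musco, J. Pachocki. Online row sampling. APPROX 2016.
- [DFH+15] C. Dwork, V. Feldman, M. Hardt, T. Pitassi, O. Reingold, A. Roth. Generalization in adaptive data analysis and holdout reuse. NIPS 2015.
- [DMVZ20] D. Doron, J. Murtagh, S. Vadhan, D. Zuckerman. Spectral sparsification via bounded-independence sampling. ICALP 2020.
- [FKN21] A. Filtser, M. Kapralov, N. Nouri. Graph spanners by sketching in dynamic streams and the simultaneous communication model. SODA 2021.
- [FWY20] K. Fountoulakis, D. Wang, S. Yang. $p$-norm flow diffusion for local graph clustering. ICML 2020.
- [GKKT15] D. Gibb, B. Kapron, V. King, N. Thorn. Dynamic graph connectivity with improved worst case update time and sublinear space. arXiv:1509.06464.
- [GKP+26a] G. Goranci, R. Kyng, M. Probst Gutenberg, Y. Zhao, G. Zöcklein. An online sparsification algorithm from the book. arXiv:2607.23098.
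- [GKP+26b] G. Goranci, R. Kyng, M. Probst Gutenberg, Y. Zhao, G. Zöcklein. Incremental all-pairs effective resistance in almost-linear time. arXiv:2612.24247.
- [GRST21] G. Goranci, H. Räcke, T. Saranurak, Z. Tan. The expander hierarchy and its applications to dynamic graph algorithms. SODA 2021.
- [KLMMS14] M. Kapralov, Y. T. Lee, C. Musco, C. Musco, A. Sidford. Single pass spectral sparsification in dynamic streams. FOCS 2014.
- [KMM+20] M. Kapralov, A. Mousavifar, C. Musco, C. Musco, N. Nouri, A. Sidford, J. Tardos. Fast and space efficient spectral sparsification in dynamic streams. SODA 2020.
- [KMP24] R. Kyng, S. Meierhans, M. Probst Gutenberg. A dynamic shortest paths toolbox: low-congestion vertex sparsifiers and their applications. STOC 2024.
- [KU11] K. S. Kedlaya, C. Umans. Fast polynomial factorization and modular composition. SIAM J. Comput., 2011.
- [LMP13] M. Li, G. L. Miller, R. Peng. Iterative row sampling. FOCS 2013.
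- [LMW26] H. Lin, V. Mirrokni, D. P. Woodruff. Near-optimal space and time cut sparsification in turnstile streams. arXiv:2611.03604.
- [LS93] N. Linial, M. Saks. Low diameter graph decompositions. Combinatorica, 1993.
- [MTVV15] A. McGregor, D. Tench, S. Vorotnikova, H. T. Vu. Densest subgraph in dynamic graph streams. MFCS 2015.
- [SaW20] S. Sawlani, J. Wang. Near-optimal fully dynamic densest subgraph. STOC 2020.
- [SS11] D. A. Spielman, N. Srivastava. Graph sparsification by effective resistances. SIAM J. Comput., 2011.
- [SW19] T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
- [Tro12] J. A. Tropp. User-friendly tail bounds for sums of random matrices. Found. Comput. Math., 2012.
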